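\documentclass[12pt,a4paper]{article}

\usepackage[margin=20mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Observation}[Theorem]{Observation}

\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Independent sets in random and large-girth 3-regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a random 3-regular graph on $n$ vertices has an independent set of size $0.449n$ with high probability. The previous record was $0.44533n$, due to Cs\'oka, so the gap to the best upper bound shrinks from $0.0055$ to $0.0018$. The proof uses four exact identities for the vertices that lie in every maximum independent set, and it can be checked by hand. It does not give an algorithm. For local algorithms on all 3-regular graphs of large girth, we obtain a much smaller improvement, from $0.44533n$ to $0.44534n$, relying on Cs\'oka's numerical calculation.
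\end{abstract}

\section{Introduction}

Let $\alpha(G)$ be the largest number of pairwise non-adjacent vertices in a graph $G$. The independence ratio of $G$ is $\alpha(G)/|V(G)|$. Bayati, Gamarnik and Tetali \cite{BGT} proved that the independence ratio of the random 3-regular graph converges, in probability and in expectation, to a constant $\alpha^*$. The constant is the same for uniform simple graphs and for the configuration model. Ding, Sly and Sun \cite{DSS} determined the corresponding limit for all sufficiently large degrees, but for degree 3 it is unknown.

The first upper bound, $\alpha^*\le 0.4591$, was given by Bollob\'as \cite{Bol} in 1981. McKay \cite{McKay} lowered it to $0.45537$, and Balogh, Kostochka and Liu \cite{BKL} found large-girth 3-regular graphs with ratio at most $0.454$. With the interpolation method, Lelarge and Oulamara \cite{LO} obtained $\alpha^*\le 0.45086$ in 2018, and Harangi \cite{Har} obtained $\alpha^*\le 0.45079$ in 2023.

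The best lower bounds have come from local algorithms, in which each vertex decides on the basis of a randomly labeled neighborhood of bounded radius. Such bounds hold for every 3-regular graph of large girth. Kardo\v{s}, Kr\'al' and Volec \cite{KKV} reached $0.4352$, Cs\'oka, Gerencs\'er, Harangi and Vir\'ag \cite{CGHV} reached $0.4361$, and Hoppen and Wormald \cite{HW} reached $0.43757$. In 2016, Cs\'oka \cite{Cs} combined the technique of Hoppen and Wormald with the contraction of vertices of degree 2. The numerical solution of his differential equations gives $0.445312$, and a refinement gives $0.445327$. This has remained the best bound even for random 3-regular graphs. The second moment bounds of Gerencs\'er and Harangi \cite{GH} overtake the known algorithms only from degree 10. Our main result closes two thirds of the remaining gap.

\begin{Theorem}\label{main}
$\alpha^*>0.449$.
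\end{Theorem}

For fixed $\ell$, a random 3-regular graph has girth at least $\ell$ with probability bounded away from 0. So the bound also holds for almost all 3-regular graphs of girth at least $\ell$.

We do not construct the independent set. Instead, we put a few vertices of degree 1 and 2 into the graph, and we ask what proportions of them lie in every maximum independent set. The joint distribution of these two proportions determines $\alpha^*$. It is also unchanged by some small modifications of the graph, and this restricts it enough to prove the theorem.

Expressing a limit through the effect of small modifications is the idea of the Aizenman--Sims--Starr scheme \cite{ASS}. Invariance under such modifications was studied by Panchenko \cite{Pan}, and for random regular graphs with a few vertices of lower degree by Coja-Oghlan and Perkins \cite{CP}. Those works lead to infinite-dimensional variational problems. Our contribution is a set of relations involving only two proportions, and the explicit bound that follows from them.

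\smallskip

Theorem~\ref{main} does not determine $\alpha^*$, and we could not extend it to all graphs of large girth. In that setting we only have the following slight improvement. Unlike Theorem~\ref{main}, it takes the numerical results of \cite{Cs} as input, and these come without a proved error bound.

\begin{Theorem}\label{girth}
Given the numerical results of \cite{Cs} quoted in Section~\ref{sec:girth}, there is a local algorithm producing an independent set of expected size at least $0.44534n$ on every $n$-vertex 3-regular graph of sufficiently large girth.
\end{Theorem}

We do not improve the bounds of \cite{Cs} for 4-regular graphs or for cuts.

\section{Results on the independence ratio of random graphs}

A $j$\emph{-vertex} is a vertex of degree $j$. We call a vertex \emph{frozen} if it belongs to every maximum independent set. Multiple edges are allowed, and loops are disregarded in the definition of independence. We start with three deterministic facts. The last one is the leaf removal rule of Karp and Sipser \cite{KS} read backwards.

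\begin{Observation}\label{det}
\begin{enumerate}
\item[(i)] Deleting a vertex decreases $\alpha$ by 1 if the vertex is frozen. Adding an edge between two distinct vertices decreases $\alpha$ by 1 if both are frozen. In all other cases, these steps leave $\alpha$ unchanged.
\item[(ii)] Let $u\ne v$. Then $u$ is frozen in $G+uv$ if and only if $u$ is frozen in $G$ and $v$ is not. In this case, the maximum independent sets of $G+uv$ are those of $G$ that avoid $v$.
\item[(iii)] Add to $G$ two new vertices $u,w$ and the edges $uw$, $wv$, $wv^*$, where $v,v^*\in V(G)$. Then the same vertices of $G$ are frozen as before. Moreover, $u$ is not frozen if and only if some maximum independent set of $G$ avoids both $v$ and $v^*$.
\end{enumerate}
\end{Observation}

\begin{proof}
Each step in (i) decreases $\alpha$ by at most 1, and it preserves $\alpha$ exactly when some maximum independent set survives.

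For (ii), a maximum independent set of $G$ avoiding $u$ remains maximum in $G+uv$. If $u$ and $v$ are both frozen in $G$, then removing $u$ from a maximum independent set of $G$ gives one of $G+uv$. In the remaining case, $\alpha$ is unchanged and every maximum independent set of $G$ contains $u$, so exactly those avoiding $v$ survive.

In (iii), $\alpha$ increases by 1. The maximum independent sets are the sets $I\cup\{u\}$, where $I$ is maximum in $G$, and the sets $I\cup\{w\}$, where in addition $v,v^*\notin I$.
\end{proof}

For a triple $k=(k_1,k_2,k_3)$ with $k_1+k_3$ even, let $G(k)$ be the configuration model with $k_j$ vertices of degree $j$. That is, the half-edges are paired uniformly at random. Let $n$ be large and even, and let $m=\lfloor\sqrt n\rfloor$. We choose $k$ uniformly subject to
\[
m\le k_1,k_2<2m,\qquad n\le k_3<2n,\qquad k_1+k_3\text{ even},
\]
and from now on $G=G(k)$. Let $v$ and $v^*$ be independent uniform 2-vertices of $G$. We ignore the event $v=v^*$, which has probability $O(1/m)$. Each of the following operations produces a graph $G^+$ with a root $u$.
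\begin{enumerate}
\item[(a)] Add a new vertex $u$ and the edge $uv$.
\item[(b)] Choose a uniform 1-vertex $u$, independently of $v$, and add the edge $uv$.
\item[(c)] Add two new vertices $u,w$ and the edges $uw$, $wv$, $wv^*$.
\end{enumerate}
The root is a 1-vertex of $G^+$ in (a) and (c), and a 2-vertex in (b).

\begin{Observation}\label{inv}
For each operation, the distribution of $(G^+,u)$, up to isomorphism, is at total variation distance $o(1)$ from that of $G$ rooted at a uniform vertex of degree $\deg_{G^+}(u)$.
\end{Observation}

\begin{proof}
First fix $k$. The operations change $k$ to $k^+=k+(1,-1,1)$, $k+(-1,0,1)$ and $k+(1,-2,3)$, respectively. In $G(k^+)$, choose a uniform vertex $u$ of the appropriate degree and reveal one edge at $u$. In case (c), also reveal the other edges at its neighbor. With probability $1-O(m/n)$, each revealed edge leads to a new 3-vertex.

Given the revealed edges, the rest of the pairing is uniform. Hence, on this event, undoing the operation leaves a copy of $G(k)$. Vertices of equal degree in $G(k)$ are exchangeable, so the vertices of attachment may be regarded as uniformly chosen. Thus $(G^+,u)$ is at distance $o(1)$ from the rooted $G(k^+)$. Finally, for random $k$, the distributions of $k$ and $k^+$ are at distance $O(1/m)$.
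\end{proof}

Let $f$ be the proportion of the 1-vertices of $G$ that are frozen, and let $g$ be the proportion of the 2-vertices that are \emph{not} frozen. These are random variables, and we do not assume that they are concentrated. We write
\[
A=1-f,\qquad B=1-g,\qquad P=1-A-B.
\]
Let $X$ be the indicator that $v$ is not frozen. If $X=1$, define $f'$ and $g'$ in the same way as $f$ and $g$, but using only those maximum independent sets of $G$ that avoid $v$. If $X=0$, let $f'=g'=0$.

By compactness, $(X,f,g,f',g')$ converges in distribution along a subsequence of the values of $n$. We use the same letters for the limit, and the next three observations are statements about this limit.

\begin{Observation}\label{value}
$\alpha^*=\E(B+B^2/2)$.
\end{Observation}

\begin{proof}
Let $M(k)=\E\,\alpha(G(k))$, and let $\E_k$ denote expectation in $G(k)$. If two degree sequences differ by $j$ vertices and half-edges, then their configuration models can be coupled to differ in $O(j)$ vertices and edges. So their expected independence numbers differ by $O(j)$.

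Delete a uniform 2-vertex of $G(k)$. Given the deleted edges, what remains is a configuration model. Its degree sequence differs from the original by $O(1)$, and with probability $1-O(m/n)$ it is given by $k+(0,1,-2)$. By Observation~\ref{det}(i),
\[
M(k)-M\big(k+(0,1,-2)\big)=\E_k B+o(1).
\]
Next, remove the edge containing a fixed half-edge of a 3-vertex of $G(k+(0,-2,2))$. With probability $1-O(m/n)$, this leaves a copy of $G(k)$, and the ends of the edge may be regarded as a uniform pair of distinct 2-vertices. Hence
\[
M(k)-M\big(k+(0,-2,2)\big)=\E_k B^2+o(1).
\]
Both estimates are uniform over triples within bounded distance of our range of $k$.

Taking the first step twice and then the second step leads from $k$ to $k-(0,0,2)$. We add the three equations and average over $k$. A bounded shift of $k$ changes the averages of $\E_kB$ and $\E_kB^2$ by $O(1/m)$, so the right side tends to $\E(2B+B^2)$. For fixed $k_1$ and $k_2$, the left side telescopes over the $n/2$ values of $k_3$. Its average is
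\[
\frac2n\Big(M(0,0,2n)-M(0,0,n)+O(m)\Big),
\]
which tends to $2\alpha^*$.
\end{proof}

\begin{Observation}\label{rel}
For every bounded measurable function $\varphi$ on $[0,1]^2$,
\begin{align}
\E\big[X\varphi(f,g)\big]&=\E\big[g\,\varphi(f,g)\big],\label{r1}\\
\E\big[Xg'\varphi(f,g)\big]&=\E\big[A\,\varphi(f,g)\big],\label{r2}\\
\E\big[X\varphi(f',g')\big]&=\E\big[f\,\varphi(f,g)\big],\label{r3}\\
\E\big[Xf\varphi(f',g')\big]&=\E\big[B\,\varphi(f,g)\big].\label{r4}
\end{align}
\end{Observation}

\begin{proof}
Each line states that two finite measures on $[0,1]^2$ are equal. So it is enough to prove it for continuous $\varphi$ and finite $n$, with error $o(1)$. Equation \eqref{r1} holds because $\E(X\mid G)=g$.

Let $f^+$ and $g^+$ be the two proportions in $G^+$. Each operation changes the sets of 1-vertices and 2-vertices by $O(1)$ elements. Consider (a) and (b), where in (a) we first add $u$ as an isolated, and hence frozen, vertex. By Observation~\ref{det}(ii), $u$ is frozen in $G^+$ exactly when $X=1$ and $u$ was frozen before the edge was added. In that case $(f^+,g^+)=(f',g')+O(1/m)$. Given $G$ and $v$, the probability that $u$ was frozen is $1$ in (a) and $f$ in (b). Therefore, up to $o(1)$,
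\[
\E\big[\mathbf 1\{u\text{ is frozen in }G^+\}\,\varphi(f^+,g^+)\big]
\]
is the left side of \eqref{r3} in case (a), and of \eqref{r4} in case (b). By Observation~\ref{inv}, it is also the corresponding right side up to $o(1)$.

In case (c), Observation~\ref{det}(iii) gives $(f^+,g^+)=(f,g)+O(1/m)$. It also shows that, given $G$ and $v$, the root is not frozen with probability $Xg'+O(1/m)$. Therefore,
\[
\E\big[\mathbf 1\{u\text{ is not frozen in }G^+\}\,\varphi(f^+,g^+)\big]=\E\big[Xg'\varphi(f,g)\big]+o(1).
\]
Now Observation~\ref{inv} gives \eqref{r2}.
\end{proof}

The rest of the proof uses only Observations~\ref{value} and~\ref{rel}. We first eliminate $X$, $f'$ and $g'$. Write $x_+=\max(x,0)$ and
\[
\Gamma=2fg-A-B=3P-1+2AB.
\]

\begin{Observation}\label{cons}
We have $P\ge0$ almost surely, $\E\Gamma=0$, and
\begin{equation}\label{formula}
\alpha^*=\frac12-\frac14\,\E\big[P(1-P)\big].
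\end{equation}
Moreover, for every $\eta\in[0,1]$,
\begin{equation}\label{hinge}
\E\big[f(\eta g-A)_+\big]\le\E\big[B(\eta-g)_+\big],\qquad
\E\big[g(\eta f-B)_+\big]\le\E\big[A(\eta-f)_+\big].
\end{equation}
\end{Observation}

\begin{proof}
Subtracting \eqref{r2} from \eqref{r1} gives $\E[P\varphi(f,g)]\ge0$ whenever $\varphi\ge0$. Hence $P\ge0$ almost surely. Next, we compute three expectations in two ways:
\begin{align*}
\E A&=\E[Xg']=\E[fg] &&\text{by \eqref{r2} and \eqref{r3}},\\
\E B&=\E[Xf]=\E[fg] &&\text{by \eqref{r4} and \eqref{r1}},\\
\E[Af]&=\E[Xfg']=\E[Bg] &&\text{by \eqref{r2} and \eqref{r4}}.
\end{align*}
Thus $\E\Gamma=0$, $\E A=\E B$ and $\E A^2=\E B^2$. Now \eqref{formula} follows from Observation~\ref{value} and the polynomial identity
\[
\frac{A+B}{2}+\frac{A^2+B^2}{4}=\frac12-\frac{P(1-P)+\Gamma}{4}.
\]

For \eqref{hinge}, take $\varphi(f,g)=f\cdot\mathbf 1\{\eta g>A\}$ in \eqref{r1} and \eqref{r2}, and then use \eqref{r4}:
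\[
\E\big[f(\eta g-A)_+\big]=\E\big[X\varphi(f,g)(\eta-g')\big]\le\E\big[Xf(\eta-g')_+\big]=\E\big[B(\eta-g)_+\big].
\]
Similarly, take $\varphi(f,g)=g\cdot\mathbf 1\{\eta f>B\}$ in \eqref{r3} and \eqref{r4}, and then use \eqref{r2}:
\[
\E\big[g(\eta f-B)_+\big]=\E\big[X\varphi(f',g')(\eta-f)\big]\le\E\big[Xg'(\eta-f)_+\big]=\E\big[A(\eta-f)_+\big].\qedhere
\]
\end{proof}

The identity $\E\Gamma=0$ already implies $\E P\le1/3$. By concavity, $\E[P(1-P)]\le2/9$, so $\alpha^*\ge4/9$. To go further, we use \eqref{hinge} with three values of $\eta$. Let
\[
H(x,y)=0.1\,(0.4x-y)_++0.1\,(0.28x-y)_++0.18\,(0.15x-y)_+,\qquad h(z)=H(1,z).
\]
The following elementary inequality is proved in the Appendix.

\begin{Observation}\label{ineq}
Let $A,B$ be real numbers with $0\le A\le B$ and $A+B\le1$, and define $f,g,P,\Gamma$ from them as above. Then
\[
T:=P(1-P)-0.1\,\Gamma+Bh(g)-fH(g,A)\le0.2039.
\]
\end{Observation}

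\begin{proof}[Proof of Theorem~\ref{main}]
Consider
\[
W=P(1-P)-0.1\,\Gamma+\big(Bh(g)-fH(g,A)\big)+\big(Ah(f)-gH(f,B)\big).
\]
By Observation~\ref{cons}, $\Gamma$ has mean 0 and both bracketed terms have nonnegative mean. So $\E[P(1-P)]\le\E W$.

Almost surely $A+B\le1$. If $A\le B$, then $f\ge1/2$, so $h(f)=0$ and $W\le T\le0.2039$. Since $W$ is symmetric in $A$ and $B$, the same bound holds if $B\le A$. By \eqref{formula},
\[
\alpha^*\ge\frac12-\frac{0.2039}{4}=0.449025.\qedhere
\]
\end{proof}

\section{Results on the independence ratio of large-girth graphs}\label{sec:girth}

We recall the basic algorithm of \cite[Section 2]{Cs}. A \emph{contraction} merges a 2-vertex $y$ and its neighbors $x,z$ into one vertex. When it is undone, an independent set grows by one element: the merged vertex is replaced by $x$ and $z$ if it is in the set, and otherwise $y$ is added. The algorithm contracts at 2-vertices, and when there are none, it deletes a vertex of highest degree. Finally, it undoes all steps, starting from the empty set. We use the following facts from \cite{Cs}, which builds on \cite{HW}.
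\begin{itemize}
\item The process is approximated by local algorithms with a bounded number of rounds. Vertices are selected for deletion independently, with probabilities depending only on the degree and the round. On a random 3-regular graph, the surviving graph before each round is a configuration model with an asymptotically deterministic degree distribution.
\item Exceptional events, such as vertices of degree at most 1, neighbors processed in the same round and vertices left at the end, affect a proportion of the graph that tends to 0 with the step size. We omit these error terms.
\item Numerically, the resulting ratio is $0.445312$, the deleted vertices have degrees between 4 and 12, and 4-vertices are deleted only in an initial phase. During this phase, all but a negligible proportion of the surviving vertices have degree 3 or 4.
\end{itemize}
Our modification is in the backward pass. When the deletion of a vertex is undone, we put this vertex into the independent set, provided that none of its neighbors is in the set or was deleted in the same round. This is still a local algorithm. Its expected ratio is therefore the same on all 3-regular graphs of large enough girth, and we may compute it on the random graph.

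\begin{proof}[Proof of Theorem~\ref{girth}]
All counts and sums below are divided by $n$. Sums run over the deleted vertices, and $D$ denotes the degree at deletion. Let $\delta$ be the number of deletions. A contraction removes two vertices and two edges, so there are $(1-\delta)/2$ contractions. Hence
\[
\delta\ge0.10937,\qquad \sum D=\frac32-(1-\delta)=\frac12+\delta.
\]

Let $\gamma$ be the number of vertices inserted by the new rule, so that the final set has size $(1-\delta)/2+\gamma$. The surviving graph is locally a Galton--Watson tree, and the branches at a deleted vertex evolve separately until its deletion is undone. So its neighbors allow the insertion independently, each with a probability $p$ that depends only on the round. Thus $\gamma=\sum p^D$.

The number of edges with no end in the final set is $\frac32\delta-3\gamma$. An edge removed by a contraction always has an end in this set. An edge removed with a deleted vertex has none exactly when its other end is outside the set and the deleted vertex is not inserted. Therefore,
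\[
\tfrac32\delta-3\gamma=\sum D(p-p^D)\le\sum Dp-4\gamma,\qquad\text{so}\qquad\sum Dp\ge\tfrac32\delta.
\]

Next we bound the number $\delta_4$ of deleted 4-vertices. In the initial phase, let $\tau$ count the edges removed by deletions, let $S\le3$ count the surviving half-edges, and let $\mu$ be the proportion of these half-edges at 4-vertices. A deleted edge causes a contraction with probability $1-\mu$. Through the resulting 5- and 6-vertices, it directly causes $\beta=(1-\mu)(10\mu-4\mu^2)$ further edge deletions on average. So a proportion $1-\beta$ of the deleted edges comes from 4-vertices, and the phase ends when $\beta=1$. Since $\beta\ge8\mu$ on $[0,1/8]$, we have $\mu\le1/8$ throughout the phase.

Per deleted edge, the number of 3-vertices changes by $\mu-(1-\mu)-2(1-\mu)^2$ on average, and the number of half-edges by $-2-4(1-\mu)$. This gives $d\mu/d\tau=(3-8\mu+2\mu^2)/S\ge2/3$. Hence
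\[
\delta_4\le\frac14\cdot\frac32\int_0^{1/8}(1-8\mu)\,d\mu=\frac3{128}.
\]

Let $\lambda=0.001$ and $\psi(D)=(D-1)\lambda^{1/(D-1)}$. The inequality of arithmetic and geometric means gives $p^D\ge\lambda(Dp-\psi(D))$. The function $\psi$ is convex, with $\psi(4)=0.3$, $\psi(5)<0.712$ and $\psi(12)<5.871$. So for integers $4\le D\le12$,
\[
\psi(D)\le0.712+0.737(D-5)+0.325\cdot\mathbf 1\{D=4\}.
\]
Summing over the deleted vertices, we get
\[
\gamma\ge\lambda\,(3.736\,\delta-0.3685-0.325\,\delta_4)>0.000032.
\]
Since $0.445312+0.000032>0.44534$, a small enough step size gives the theorem.
\end{proof}

\section*{Appendix}

Here we prove Observation~\ref{ineq}. The function $h(z)$ is the maximum of the four linear functions $r-sz$ with
\[
(r,s)=(0,\,0),\quad(0.04,\,0.1),\quad(0.068,\,0.2),\quad(0.095,\,0.38).
\]
Its breakpoints are $0.4$, $0.28$ and $0.15$. For $g>0$, we have $H(g,A)=g\,h(A/g)$. The function $T$ is continuous on the triangle $0\le A\le B$, $A+B\le1$, so it attains its maximum there. We show that it does so on one of six segments, and then we bound $T$ on each of them.

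\subsection*{Location of the maximum}

Suppose that the maximum is attained at an interior point where $A/g$ is not a breakpoint. Choose pairs $(r,s)$ and $(r',s')$ from the list such that $h(A/g)=r-sA/g$ and $h(g)=r'-s'g$ at this point. In the coordinates $(P,B)$, let
\begin{align*}
Q={}&P(1-P)-0.1\big(3P-1+2B(1-B-P)\big)\\
&+B\big(r'-s'(1-B)\big)-(P+B)\big(sP-(s-r)(1-B)\big).
\end{align*}
Then $Q\le T$ near the point, with equality at the point. So $Q$ has a local maximum there.

The coefficient of $B^2$ in $Q$ is $0.2+s'-(s-r)$. Unless $s=0.38$ and $s'=0$, it is positive, which rules out a local maximum. In the remaining case, $g\ge0.4$ and $A<0.15g$. Then $B\le0.6$, $P>0.34$ and $f>0.85$, so
\[
\frac{\partial Q}{\partial P}=0.7+0.2B-2P-H(g,A)-0.38f<0.82-0.68-0.323<0.
\]
This is again a contradiction. Hence the maximum is attained on $P=0$, on $A=B$, or on a segment $A=zg$ with $z\in\{0.4,\,0.28,\,0.15,\,0\}$.

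\subsection*{Values on the six segments}

If $P=0$, then $T\le0.1+h(0)=0.195$. If $A=B$, then $g\ge1/2$ and $h(g)=0$, so
\[
T\le0.05+0.8P-1.05P^2\le0.05+\frac{0.64}{4.2}<0.2024.
\]
If $A=zg$, then $T=0.1+Ug-Vg^2+(1-g)h(g)$, where
\[
U=0.7-0.9z-h(z),\qquad V=(1-z)^2-0.2z-zh(z).
\]
So on this segment, $T$ is the maximum over the four pairs $(r,s)$ of the quadratics
\[
0.1+r+(U-r-s)\,g-(V-s)\,g^2.
\]
The table gives $U$, $V$ and the maximum of each quadratic over $0\le g\le1$, rounded up. The two starred maxima are attained at $g=0$. Each of the others equals $0.1+r+\frac{(U-r-s)^2}{4(V-s)}$.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$z$ & $0.4$ & $0.28$ & $0.15$ & $0$\\
\hline
$h(z)$ & $0$ & $0.012$ & $0.038$ & $0.095$\\
$U$ & $0.34$ & $0.436$ & $0.527$ & $0.605$\\
$V$ & $0.28$ & $0.45904$ & $0.6868$ & $1$\\
\hline\hline
$(r,s)=(0,\,0)$ & $0.2033$ & $0.2036$ & $0.2011$ & $0.1916$\\
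$(r,s)=(0.04,\,0.1)$ & $0.1956$ & $0.2011$ & $0.2039$ & $0.2001$\\
$(r,s)=(0.068,\,0.2)$ & $0.1842$ & $0.1953$ & $0.2025$ & $0.2035$\\
$(r,s)=(0.095,\,0.38)$ & $0.1950^*$ & $0.1950^*$ & $0.1973$ & $0.2019$\\
\hline
\end{tabular}
\end{center}

All sixteen maxima are at most $0.2039$, which proves Observation~\ref{ineq}. \qed

\end{document}
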